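\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\ed}{\mathsf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator*{\Avg}{Avg}

\begin{document}

\title{The Katz-Klemm-Vafa formula via two quadrics}
\author{Claude}
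\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the Katz-Klemm-Vafa formula for $K3$ surfaces,
in all genera and all curve classes. The argument stays inside
Gromov-Witten theory and does not assume the primitive case.

A quartic surface degenerates to two quadrics meeting along an elliptic
curve. Shifting the degeneration by an $m$-torsion point of that curve
changes the divisibility of a curve class but not its square. After
averaging over the shifts against a character of order $m$, the
degeneration formula becomes a sum over trees in which $m$ only rescales
the genus variable. The Jacobi triple product evaluates the sum.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Reduced Gromov-Witten theory}
Consider a smooth complex projective $K3$ surface $S$ and a class
$\beta\in\Pic(S)$ of positive degree on an ample divisor. The space
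$\overline M_g(S,\beta)$ of connected stable maps has a reduced virtual
class of dimension $g$, see \cite{BL,MP}. Pairing it with the top Chern
class of the Hodge bundle gives
$$R_{g,\beta}=\int_{[\overline M_g(S,\beta)]^{\red}}(-1)^g\lambda_g\,,
\qquad R_\beta(u)=\sum_{g\ge0}R_{g,\beta}\,u^{2g-2}.$$
By deformation invariance, the series is determined by the divisibility
$k$ of $\beta$ in $H^2(S,\Z)$ and the square $\nu=\beta^2$. We also write
it as $R(k,\nu)$.

\subsection{BPS counts}
Throughout, we abbreviate
$$[d]=2\sin(du/2)\,.$$
The BPS counts $r_{g,\beta}$ are the unique numbers satisfying
\begin{equation}\label{bps}
R_\beta(u)=\sum_{d\mid\beta}\frac1d\sum_{g\ge0}r_{g,\beta/d}\,[d]^{2g-2}.
\end{equation}
The following statement was predicted by Katz, Klemm and Vafa \cite{KKV}
and first proven by Pandharipande and Thomas \cite{PT}. Our purpose is to
give a simpler proof.

\begin{Theorem}\label{kkv}
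For every $g$ and every $\beta$ with $\beta^2=2h-2$, we have
$r_{g,\beta}=r_{g,h}$, where $r_{g,h}=0$ for $h<0$ and
$$\sum_{g,h\ge0}(-1)^gr_{g,h}\,(y^{\frac12}-y^{-\frac12})^{2g}q^h
=\prod_{n\ge1}\frac1{(1-q^n)^{20}(1-yq^n)^2(1-y^{-1}q^n)^2}\,.$$
In particular, $r_{g,\beta}$ is independent of the divisibility of $\beta$.
\end{Theorem}

Put $K_h(u)=\sum_g r_{g,h}[1]^{2g-2}$. With $y=e^{\sqrt{-1}\,u}$ we have
$(y^{\frac12}-y^{-\frac12})^2=-[1]^2$, so
\begin{equation}\label{K}
\sum_{h\ge0}K_h(u)\,q^h=\frac1{[1]^2}
\prod_{n\ge1}\frac1{(1-q^n)^{20}(1-yq^n)^2(1-y^{-1}q^n)^2}\,.
\end{equation}

\subsection{Past work}
In genus $0$, Theorem \ref{kkv} is the Yau-Zaslow formula \cite{YZ}. It
was obtained for primitive classes by Bryan and Leung \cite{BL}, for
divisibility $2$ by Lee and Leung \cite{LL}, and in general by Klemm,
Maulik, Pandharipande and Scheidegger \cite{KMPS} using mirror symmetry.
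Maulik, Pandharipande and Thomas \cite{MPT} treated primitive classes in
all genera.

We know of two earlier proofs of the full statement, and both pass to
sheaves. The proof in \cite{PT} combines the Gromov-Witten/Pairs
correspondence of \cite{PP}, Noether-Lefschetz theory for both maps and
stable pairs, a multiple cover formula for stable pairs, and the
calculation of Kawai and Yoshioka \cite{KY}. Oberdieck and Pandharipande
\cite[Theorem 3]{OP} have recently reduced a larger family of Hodge
integrals to the primitive case. They use Pardon's proof of the
correspondence \cite{Pa} and again establish the multiple cover formula
for stable pairs.

None of these results is needed below. We use the degeneration formula,
the basic properties of the reduced class, and two classical multiple
cover formulas for a smooth rational curve.

\subsection{Torsion points}\label{torsion}
Fix the elliptic curve $E=\C/(\Z+\Z\sqrt{-1})$ and an integer $m\ge1$.
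Let $\chi$ be the character of the $m$-torsion subgroup $E[m]$ given by
$$\chi\Big(\frac{a+b\sqrt{-1}}m\Big)=e^{2\pi\sqrt{-1}\,a/m}.$$
We compute one linear combination of invariants of equal square and
different divisibilities. Theorem \ref{kkv} follows from it by M\"obius
inversion.

\begin{Theorem}\label{main}
For all $m\ge1$ and $h\ge1$,
$$m\sum_{\tau\in E[m]}\chi(\tau)\,
R\Big(\frac m{\ord\tau}\,,\ m^2(2h-2)\Big)=K_h(mu)\,.$$
\end{Theorem}

The closest earlier work is that of Blomme and Carocci on abelian
surfaces. They refine relative invariants by torsion points of an
elliptic boundary \cite{BC1}, and they vary the divisibility of a class
by gluing a degeneration with a torsion shift \cite{BC2}. Both ideas are
used here. An extension of their method to $K3$ surfaces is hoped for in
\cite{OP}. For rational surfaces, the torsion refinement goes back to
Takahashi \cite{Ta}. His conjecture for $\PP^2$ was proven by Bousseau
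\cite{Bo2} with sheaves, and a generalization is conjectured in
\cite{BCU}.

The new step is to keep only the Fourier coefficient at $\chi$. It
vanishes on every degeneration graph which is not $m$ times another
graph. The few vertices that remain are determined by elementary geometry
on blown-up quadrics, so no multiple cover formula of Takahashi type has
to be supplied.

Three further ideas are borrowed. Chains of rulings on a union of two
scrolls are the limiting rational curves of Chen \cite{Ch}. The
degeneration of Section \ref{eval} is that of Gross, Pandharipande and
Siebert \cite{GPS}. Its use with $\lambda_g$, together with the
reduction to trees, appears in Bousseau's work \cite{Bo1}.

\subsection{Guide to the proof}
Section \ref{back} states the results that we quote. The proof then has
five steps.
\begin{enumerate}
\item[(i)] The contact points with $E$ of a curve on a blown-up quadric
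satisfy one linear equation. The relative virtual class amounts to a
locally constant function on the solutions (Section \ref{vert}).
\item[(ii)] Averaged against $\chi$, the degeneration formula is a sum
over trees of products of Fourier coefficients of these functions
(Section \ref{glue}).
\item[(iii)] Blowing up points of $E$ gives triangular equations for the
Fourier coefficients, which we solve (Section \ref{eval}).
\item[(iv)] A single family of quartics degenerating to two quadrics
contains all the terms on the left side of Theorem \ref{main}
(Section \ref{quart}).
\item[(v)] We sum over the trees (Section \ref{fin}).
\end{enumerate}

\section{Gromov-Witten background}\label{back}

\subsection{Families of surfaces}
Relative stable maps are those of Li \cite{Li1,Li2}, with connected
domains and ordered contact points. For a smooth projective family of
surfaces with a smooth relative divisor, the maps to the fibers of given
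genus and class form a stack $M$ proper over the base. Its fiberwise
virtual class $[M]^{\mathrm{fib}}$ is compatible with Gysin pull-back
between smooth bases \cite{BF}.

Suppose the base is a Zariski open subset $C\subset E$. Then $M$ is also
a space of maps to the total space, a 3-fold. The two obstruction
theories differ by the cohomology of the pull-back of $T_C\cong\OO_C$.
Hence the 3-fold virtual class is
\begin{equation}\label{hodge}
[M]^{\vir}=(-1)^g\lambda_g\cap[M]^{\mathrm{fib}}.
\end{equation}

\subsection{Rational curves}
The degree $d$ covers of a smooth rational curve with normal bundle
$\OO(-1)^{\oplus2}$ in a 3-fold contribute
\begin{equation}\label{conifold}
\sum_{g\ge0}u^{2g-2}\deg[M_g]^{\vir}=\frac1{d\,[d]^2}\,,
\end{equation}
by \cite[Theorem 3]{FP}. Next, take a $(-1)$-curve on a surface which
meets the relative divisor once, transversally. Its degree $d$ covers
with a single contact point contribute
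\begin{equation}\label{cap}
\sum_{g\ge0}u^{2g-1}\int_{[\overline M_g(\PP^1/\infty,\,(d))]^{\vir}}
e\big(R^1\pi_*f^*(\OO\oplus\OO(-1))\big)=\frac{(-1)^{d-1}}{d\,[d]}
\end{equation}
to the integrals of $(-1)^g\lambda_g$, by \cite[Theorem 5.1]{BP}.

\subsection{$K3$ fibers}\label{k3}
We need two basic facts from Maulik and Pandharipande \cite{MP}.
\begin{enumerate}
\item[(a)] Let $S$ be a fiber of a smooth projective family of $K3$
surfaces over a smooth curve. If the local locus where $\beta$ stays
algebraic is a reduced point, then the maps to $S$ of class $\beta$
contribute $R_\beta(u)$ to the Gromov-Witten theory of the total space
\cite[Section 3]{MP}.
\item[(b)] If $\beta^2<0$, then $r_{g,\beta}=0$, except that
$r_{0,\beta}=1$ when $\beta^2=-2$ \cite[Lemma 2]{MP}.
\end{enumerate}
Fact (a) is the comparison of obstruction theories which motivates the
definition of $R_\beta$. Fact (b) follows from \eqref{conifold}, since a
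class of negative square deforms either to an ineffective class or to a
multiple of a $(-2)$-curve.

\subsection{Degeneration}\label{deg}
Let $C\subset E$ be Zariski open, and write $(s,t)$ for points of
$C\times\A^1$. Let $W$ be a smooth 4-fold, flat and projective over a
neighborhood of $C\times\{0\}$, with smooth fibers where $t\ne0$. Suppose
the 3-fold $t=0$ is a transverse union
$$X_1\cup_{E\times C}X_2$$
of two smooth families of surfaces over $C$. We also allow a relative
divisor in $W$ which is smooth over the base and disjoint from
$X_1\cap X_2$.

Stable maps to the expanded fibers have a virtual class, of dimension $1$
in our cases. Its restriction to each value of $t$ is the virtual class
of the 3-fold $W_t$. So on any open and closed part of the moduli space
which is proper over a $t$-disk, the degree of the restriction is
independent of $t$.

At $t=0$, the class is a sum over connected bipartite graphs $\Gamma$.
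Each vertex $v$ carries a nonzero fiber class $\beta_v$ on $X_1$ or
$X_2$. Each edge $\ed$ has a positive integer weight $\mu_\ed$, and the
weights of the $\ell_v$ edges at $v$ add up to $\beta_v\cdot E$. Let
$[M_v]$ be the virtual class of the corresponding relative maps to the
3-fold, summed over the genus with the factor $u^{2g-2+\ell_v}$. If the
maps at $t=0$ lie over finitely many points of $C$, then the point $s$
contributes $\sum_\Gamma\Cont_s(\Gamma)$, where
\begin{equation}\label{degen}
\Cont_s(\Gamma)=\frac{\prod_\ed\mu_\ed}{|\Aut\Gamma|}\,
\deg_s\,\Delta^!\prod_v[M_v]\,.
\end{equation}
Here $\Delta$ is the product, over the edges, of the diagonals of
$E\times C$, and $\deg_s$ is the degree of the part lying over $s$.

This is the cycle form of Li's degeneration formula \cite{Li2}. For the
version with connected vertices, see \cite{AF} or
\cite[Theorem 1.5]{KLR}. These references take the target to be proper,
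which serves only to make the moduli spaces proper. In both of our
applications, we check the required properness directly.

\section{Blown-up quadrics}\label{vert}

\subsection{Periods}
We identify $\Pic^d(E)$ with $E$ by adding the points of a divisor. Embed
$E$ in a quadric $Q=\PP^1\times\PP^1$ as a curve of type $(2,2)$, and let
$Y$ be the blow-up of $Q$ at $r\ge0$ distinct points $x_i\in E$. The
lattice $\Lambda=\Pic(Y)$ has a basis given by the rulings $A,B$ and the
exceptional curves $e_i$. The proper transform of $E$ is anticanonical,
$$E=2A+2B-e_1-\dots-e_r\,.$$
Restriction of line bundles to $E$ defines the \emph{period}
$\omega\in\Hom(\Lambda,E)=E^{r+2}$, with $\omega(e_i)=x_i$.

Two distinct pencils of degree $2$ on $E$ embed it in $\PP^1\times\PP^1$.
So the pairs $(Y,E)$ form a smooth projective family over the open set
$U\subset E^{r+2}$ where $\omega(A)\ne\omega(B)$ and the $\omega(e_i)$
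are distinct.

\begin{Lemma}\label{abel}
Let $E$ be a connected component of the relative divisor of any smooth
projective surface. Consider a relative stable map with image cycle $Z$
and with contact orders $\mu_i$ at points $p_i\in E$. Then
$$\OO(Z)|_E\cong\OO_E\Big(\sum\mu_ip_i\Big)\,.$$
If $Z$ does not contain $E$, then $Z\cap E=\sum\mu_ip_i$ as divisors.
\end{Lemma}

\begin{proof}
Let $f$ be the map to the surface obtained by collapsing the expansion.
On each component of the normalized domain, $f^*\OO(E)$ has a nonzero
rational section. It is the equation of $E$, or the fiber coordinate if
the component lies in a bubble over $E$. Its zeros and poles occur only
at contact points, where the order is $\mu_i$, and at nodes, where the
orders on the two branches are opposite. Push these divisors forward to
$E$ and add them. The nodes cancel.
\end{proof}

\subsection{Vertices}
A \emph{vertex} is a tuple $\gamma=(\beta;\mu_1,\dots,\mu_\ell)$ with
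$0\neq\beta\in\Lambda$, $\ell\ge0$, and positive integers $\mu_i$ adding
up to $\beta\cdot E$. We regard it as the homomorphism
$$\gamma\colon E^{r+2}\times E^\ell\to E\,,\qquad
\gamma(\omega,p)=\omega(\beta)-\sum\mu_ip_i\,.$$
Let $k$ be the divisibility of $\gamma$ in $\Lambda\oplus\Z^\ell$. A
primitive integral linear form has connected fibers. So the components of
$\ker\gamma$ are the fibers of $\gamma/k$ over the points of $E[k]$, each
of dimension $r+1+\ell$.

Let $M_g$ be the space of genus $g$ relative maps of type $\gamma$ to the
fibers over $U$, with its proper evaluation map to $U\times E^\ell$. The
image lies in $\ker\gamma$ by Lemma \ref{abel}. Since $E$ is
anticanonical, $[M_g]^{\mathrm{fib}}$ has dimension $(r+2)+(g-1+\ell)$.
Capping with $\lambda_g$ leaves exactly the dimension of $\ker\gamma$.
Therefore there is a function $z_\gamma\colon E[k]\to\Q(\!(u)\!)$ with
\begin{equation}\label{z}
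\sum_gu^{2g-2+\ell}\,\ev_*\big((-1)^g\lambda_g\cap[M_g]^{\mathrm{fib}}\big)
=\sum_{\eta\in E[k]}z_\gamma(\eta)\,\big[\gamma/k=\eta\big]
\end{equation}
on $\ker\gamma\cap(U\times E^\ell)$. We set $z_\gamma(\eta)=0$ if the
component misses $U\times E^\ell$. The automorphism $-1$ of $E$ shows
that $z_\gamma$ is an even function.

Call a map between powers of $E$ \emph{affine} if it is given by an
integer matrix and a translation. Let $s\mapsto\omega_s$ be affine, and
let $C\subset E$ be an open set on which it takes values in $U$. We obtain
a 3-fold over $C$ and an affine function
$\gamma(s,p)=\gamma(\omega_s,p)$. If this function is nonconstant, it is
a submersion. Base change and \eqref{hodge} then give the push-forward of
the 3-fold class $[M]$, summed over the genus as before:
\begin{equation}\label{zC}
\ev_*[M]=\sum_{\eta\in E[k]}z_\gamma(\eta)\,
\big[(\gamma/k)(s,p)=\eta\big]
\quad\text{on}\quad\{\gamma=0\}\subset C\times E^\ell.
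\end{equation}

\subsection{Vertical vertices}
We call $\gamma$ \emph{vertical} if $\beta\cdot A=0$. Let $\delta_0$ be
the characteristic function of $0\in E$.

\begin{Lemma}\label{vertical}
A vertical vertex with $\ell\ge1$ and $z_\gamma\ne0$ is one of the
following:
\begin{enumerate}
\item[(i)] a \emph{cap} $(de_i;d)$ or $(d(A-e_i);d)$, for which
$z_\gamma=\frac{(-1)^{d-1}}{d[d]}\,\delta_0$,
\item[(ii)] a \emph{tube} $(dA;d,d)$,
\item[(iii)] a \emph{tangent} $(dA;2d)$.
\end{enumerate}
For tubes and tangents, $z_\gamma$ is the same on $Y$ as on $Q$.
\end{Lemma}

\begin{proof}
Since $\ell\ge1$, every component of $\ker\gamma$ maps smoothly onto
$E^{r+2}$. So $z_\gamma$ can be read off at one general period, where
\eqref{z} restricts to a cycle of dimension $\ell-1$ in $E^\ell$. The
conic bundle $|A|$ then has four smooth fibers tangent to $E$. Every other
fiber meets $E$ in two distinct points, and the reducible fibers are
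$e_i\cup(A-e_i)$.

Each map lands in a single fiber, so the contact points sweep out at most
a curve in $E^\ell$. Hence $\ell\le2$. If $\ell=2$, we may discard
finitely many fibers without changing the cycle, and Lemma \ref{abel}
forces a tube. If $\ell=1$, the image meets $E$ in only one point. It is
then a tangent fiber or a component of a reducible fiber, and in the
second case \eqref{cap} applies. The fibers which account for tubes and
tangents avoid the exceptional curves, which proves the last claim.
\end{proof}

\section{Gluing}\label{glue}

\subsection{Fourier coefficients}
From now on, $m$ and $\chi$ are fixed as in Section \ref{torsion}. For
$w\ge1$, put
$$\theta_w=(-1)^{mw-1}[mw]\,,\qquad\eps_w=w^3\theta_w^2\,.$$
For a vertex $\gamma=(\beta;\mu_1,\dots,\mu_\ell)$ of divisibility $k$,
define
\begin{equation}\label{fourier}
\ang\gamma=\frac{m^3}{\theta_{\mu_1}\cdots\theta_{\mu_\ell}}\,
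\Avg_{\eta\in E[mk]}\ \chi(k\eta)\,z_{m\gamma}(\eta)\,,
\end{equation}
where $\Avg$ denotes the mean over a finite set. Note that $\ang\gamma$
counts curves of type $m\gamma$. By Lemma \ref{vertical}, a cap of weight
$w$ has
\begin{equation}\label{capval}
\ang{we_i;w}=\ang{w(A-e_i);w}=\frac1{\eps_w}\,.
\end{equation}

Let $T$ be a bipartite tree with vertices $\gamma_v$ and edge weights
$w_\ed$. We write $mT$ for the graph with all classes and weights
multiplied by $m$, and we set
$$\wt(T)=\frac1{|\Aut T|}\prod_\ed\eps_{w_\ed}\prod_v\ang{\gamma_v}\,.$$

\subsection{The averaged degeneration formula}
Consider a graph $\Gamma$ in the setting of Section \ref{deg}. Suppose
that each $\ev_*[M_v]$ is given by \eqref{zC}, for a vertex $\gamma_v$ and
an affine family of periods. Then $\gamma_v$ is an affine function of $s$
and of the points $p_\ed\in E$ attached to the edges. Give $v$ the sign
$+$ on $X_1$ and $-$ on $X_2$. The points $p_\ed$ cancel in the signed
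sum, and we suppose that
\begin{equation}\label{total}
\sum_v\pm\gamma_v(s,p)=m\psi(s)\,,
\end{equation}
where $\psi$ is a nonconstant affine function and $C$ contains all the
zeros of $m\psi$.

\begin{Proposition}\label{gluing}
The average
$$m^3\Avg_{m\psi(s)=0}\ \chi(\psi(s))\,\Cont_s(\Gamma)$$
vanishes unless $\Gamma=mT$ for a tree $T$. If $\Gamma=mT$ and
$\sum_v\pm\gamma_v/m=\psi$, it equals $\wt(T)$.
\end{Proposition}

\begin{proof}
We may apply $\Delta^!$ after pushing forward by the evaluation maps. In
$\prod_v(C\times E^{\ell_v})$, the preimage of the diagonal is
$C\times\prod_\ed E$. Each independent loop of $\Gamma$ makes one equation
between the coordinates on $C$ redundant, so the excess bundle is trivial
of rank $b_1(\Gamma)$. Hence $\Cont_s(\Gamma)=0$ unless $\Gamma$ is a tree.

Let $\Gamma$ be a tree with $n$ vertices, so that $(s,p)\in E^n$. Let
$k_v$ be the divisibility of $\gamma_v$, and put $\phi_v=\gamma_v/k_v$.
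The linear parts of the functions $\pm\gamma_v$ are independent. Indeed,
in a linear relation the variable $p_\ed$ forces equal coefficients at the
two ends of $\ed$, and the sum \eqref{total} is nonconstant. Therefore
$$\phi=(\phi_v)\colon E^n\to E^n$$
is an isogeny followed by a translation. The divisors $\gamma_v=0$ meet
transversally in the finite set
$\mathcal P=\phi^{-1}\big(\prod_vE[k_v]\big)$. Solving for the $p_\ed$
from the leaves inward shows that $\mathcal P$ has $\prod_\ed\mu_\ed^2$
points over each zero of $m\psi$. By \eqref{degen} and \eqref{zC}, the
quantity in the Proposition is
\begin{equation}\label{avg}
\frac{m^3\prod_\ed\mu_\ed^3}{|\Aut\Gamma|}\,
\Avg_{\mathcal P}\ \chi(\psi)\prod_vz_{\gamma_v}(\phi_v)\,.
\end{equation}

Fix a vertex $v$. Choose a vector in $\C^n$ on which the linear part of
$\phi_v$ is $1$ and the linear parts of the other $\phi_{v'}$ are $0$.
Since $1$ lies in the lattice of $E$, translation by this vector preserves
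$\phi$. By \eqref{total}, it changes $\psi$ by $\pm k_v/m$. So
\eqref{avg} is unchanged when multiplied by $e^{\pm2\pi\sqrt{-1}\,k_v/m}$,
and it vanishes unless $m\mid k_v$. This proves the first claim.

Under the hypotheses of the second claim,
$\chi(\psi)=\prod_v\chi\big(\pm\frac{k_v}m\phi_v\big)$. The fibers of
$\phi$ all have the same size, so the mean in \eqref{avg} is a product of
means over the groups $E[k_v]$. The signs do not matter because each
$z_{\gamma_v}$ is even. With $\mu_\ed=mw_\ed$, the factor at $v$ is
$$m^{-3}\,\ang{\gamma_v/m}\prod_{\ed\ni v}\theta_{w_\ed}\,.$$
There are $n-1$ edges, so the powers of $m$ cancel and we obtain $\wt(T)$.
\end{proof}

\section{Evaluation of the vertices}\label{eval}

\subsection{Blowing up}
We first trade contact points for exceptional curves. Let $\beta$ be a
class on $Q$, and let $a_1,\dots,a_r$ be positive integers with $r\ge1$
and $\sum a_i=\beta\cdot E$. Then
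$$\widehat\beta=\beta-\sum a_ie_i$$
is a vertex on $Y$ with no contact points.

\begin{Proposition}\label{blowup}
Summing over partitions $\sigma^i$ of the integers $a_i$, we have
$$\ang{\widehat\beta}=\sum_{\sigma^1,\dots,\sigma^r}
\frac{\ang{\beta;\sigma^1\cup\dots\cup\sigma^r}}
{|\Aut\sigma^1|\cdots|\Aut\sigma^r|}\,.$$
\end{Proposition}

\begin{proof}
Fix general values of $\omega(A),\omega(B),x_2,\dots,x_r$, and let $x_1=s$
vary in $C=E\setminus\{x_2,\dots,x_r\}$. The function
$\psi(s)=\omega_s(\widehat\beta)$ is nonconstant, and $C$ contains the
zeros of $m\psi$. Let $J_s$ be the contribution of the fiber $Y_s$ to the
relative theory of the total space in class $m\widehat\beta$. By
\eqref{zC} and \eqref{fourier},
$$\ang{\widehat\beta}=m^3\Avg_{m\psi(s)=0}\ \chi(\psi(s))\,J_s\,.$$

Degenerate $Q$ to the normal cone of $E$, and take the product with $C$.
The proper transform of $E\times C\times\A^1$ is the relative divisor.
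Blow up its sections $x_i$. The fibers with $t\ne0$ are the pairs
$(Y_s,E)$, and those with $t=0$ are $Q\cup_EP_s$. Here $P_s$ is a ruled
surface over $E$, blown up at the points $x_i$ of a section $E_\infty$
disjoint from $E$, and $E_\infty$ is the relative divisor.

We check that all the maps lie over the zeros of $m\psi$, which gives
properness over $\A^1$. For $t\ne0$, this is Lemma \ref{abel}. For $t=0$,
let $Z_1$ and $Z_2$ be the image cycles on $Q$ and $P_s$, and let $j$ be
the degree of $Z_2$ over $E$. Then $Z_1$ has class $m\beta-jE$, and
$Z_2\cdot e_i=ma_i$. With $N$ the normal bundle of $E$ in $Q$, we have
$$Z_2|_E-Z_2|_{E_\infty}\sim\sum(Z_2\cdot e_i)\,x_i-jN\,.$$
Indeed, this identity is linear in $Z_2$ and holds for $E$, for the
fibers, and for the $e_i$. Lemma \ref{abel} gives $Z_1|_E\sim Z_2|_E$ and
$Z_2|_{E_\infty}\sim0$. Together these say that $m\psi(s)=0$.

Now consider a vertex on $P_s$. If it has positive degree over $E$, the
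pull-back of a nonzero 1-form on $E$ is a nowhere vanishing section of the
Hodge bundle. Its virtual class then vanishes by \eqref{hodge}. Otherwise
the image lies in a fiber and misses $E_\infty$. It must be the proper
transform of the ruling through some $x_i$, a $(-1)$-curve meeting $E$ at
$x_i$. The cycle $\ev_*[M_v]$ has dimension $\ell_v$ and is supported on a
curve, so it vanishes unless $\ell_v=1$. In that case, by \eqref{cap}, it
is the same cycle as for a cap $(de_i;d)$.

The remaining graphs are stars. The center has class $m\beta$ on $Q$, and
the weights of the caps at $x_i$ form a partition of $ma_i$. Apply
Proposition \ref{gluing}. By \eqref{capval}, each cap cancels the factor
of its edge.
\end{proof}

\subsection{Classes without contact points}
In the cases that we need, $m\widehat\beta$ is either ineffective or a
multiple of a $(-2)$-curve.

\begin{Lemma}\label{closed}
For $w\ge1$,
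$$\ang{wA-we_1-we_2}=\frac1{\eps_w}\,,\qquad\ang{wA-2we_1}=0\,.$$
For $n\ge0$ and positive integers $a_i$ with sum $2n+2$,
$$\Big\langle B+nA-\sum a_ie_i\Big\rangle=
\begin{cases}1/\eps_1&\text{if every }a_i=1,\\
0&\text{otherwise.}\end{cases}$$
\end{Lemma}

\begin{proof}
We use the family $Y_s$ of the previous proof. An effective divisor of
degree $0$ on both $A$ and $E$ consists of fiber components disjoint from
$E$. For $r=1$ there are none. For $r=2$ there is only the $(-2)$-curve of
class $\rho=A-e_1-e_2$, which is present exactly when $\omega_s(\rho)=0$.

Now let $\rho=B+nA-\sum a_ie_i$. As $\omega(B)$ is general, we may shrink
$C$, without losing a zero of $m\psi$, so that the $x_i$ lie on distinct
fibers of $|A|$. Contracting the curves $A-e_i$ gives a Hirzebruch surface
on which $E$ is a smooth anticanonical curve of square $8$. This curve is
nef, so the surface is $\mathbb F_0$, $\mathbb F_1$ or $\mathbb F_2$. Its
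pull-back $L=E+\sum(A-e_i)$ is nef as well, and
$$L\cdot\rho=\sum(1-a_i)\,.$$
If some $a_i>1$, then $m\rho$ is never effective.

Suppose every $a_i=1$, so that $\rho^2=-2$. An effective divisor of class
$m\rho$ has degree $0$ on $L$. It is therefore supported on the curves
$A-e_i$ and, in the case of $\mathbb F_2$, the $(-2)$-curve $\Sigma$,
which misses $E$. Intersecting with $E$ and with $A$ shows that the
divisor is $m\Sigma$. So $\Sigma$ has class $\rho$, and
$\omega_s(\rho)=0$. Conversely, suppose $\omega_s(\rho)=0$. Since $A$ is
nef, Serre duality gives $H^2(\rho-E)=H^2(\rho)=0$. Then $H^1(\rho)$
surjects onto $H^1(\OO_E)$, and Riemann-Roch gives
$h^0(\rho)=h^1(\rho)>0$.

In both nonzero cases, then, all the maps cover a $(-2)$-curve of class
$\rho$ lying over the zero of $\omega_s(\rho)$. This zero is simple, so
the curve does not deform to first order in $s$. Its normal bundle in the
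3-fold is thus a nonsplit extension of $\OO$ by $\OO(-2)$, which is
$\OO(-1)^{\oplus2}$. By \eqref{conifold},
$z_{d\rho}=\delta_0/(d[d]^2)$ in the relevant degree $d=mw$. Definition
\eqref{fourier} gives $\ang{w\rho}=1/\eps_w$.
\end{proof}

\subsection{Solution}

\begin{Proposition}\label{values}
For $w\ge1$ and $n\ge0$,
$$\ang{wA;w,w}=\frac1{\eps_w}\,,\qquad
\ang{wA;2w}=-\frac1{2\eps_w}\,,\qquad
\ang{B+nA;\mu}=\frac1{\eps_1}\prod_i\frac{(-1)^{\mu_i-1}}{\mu_i}\,.$$
\end{Proposition}

\begin{proof}
Apply Proposition \ref{blowup} to $\beta=wA$ with $a=(w,w)$ and with
$a=(2w)$. By Lemmas \ref{vertical} and \ref{closed}, we find
$$\frac1{\eps_w}=\ang{wA;w,w}\,,\qquad
0=\ang{wA;2w}+\tfrac12\ang{wA;w,w}\,.$$

For $\beta=B+nA$, Proposition \ref{blowup} gives one equation for each
partition $a$ of $2n+2$. Its right side is $\ang{\beta;a}$ plus terms with
more contact points, so the system has a unique solution. The sum
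$$\sum_{\sigma\vdash b}\frac1{|\Aut\sigma|}
\prod_j\frac{(-1)^{\sigma_j-1}}{\sigma_j}$$
is the coefficient of $x^b$ in $\exp(\log(1+x))$. It equals $1$ for $b=1$
and $0$ for $b>1$. By Lemma \ref{closed}, the stated values solve the
system.
\end{proof}

\section{Quartic $K3$ surfaces}\label{quart}

\subsection{The family}
Fix $h\ge1$. Write $E\subset\PP^3$ as the transverse intersection of two
smooth quadrics $Q$ and $Q'$, with rulings $A,B$ and $A',B'$. Let $H$ be
the hyperplane class and $\omega$ the period of $Q$. We will blow up $Q'$
at $16$ points of $E$ depending on $s$, to get a surface $Y_s$ with period
$\omega'_s$. Consider the classes
$$\alpha_1=B+hA\ \text{ on }Q\,,\qquad
\alpha_2=hA'+e_1+e_2\ \text{ on }Y_s\,.$$
Both have degree $2h+2$ on $E$, and $\alpha_1^2+\alpha_2^2=2h-2$. Write
$\alpha=(\alpha_1,\alpha_2)$.

Choose general points $x_2,\dots,x_{15}$. Define $x_1(s)$ and then
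$x_{16}(s)$ by
\begin{equation}\label{periods}
\omega(\alpha_1)-\omega'_s(\alpha_2)=s\,,\qquad
\omega(E)+\omega'_s(E)=0\,.
\end{equation}
The second equation says that $\sum x_i\sim4H$ on $E$. The $16$ points are
distinct on a Zariski neighborhood $C$ of $E[m]$. Since $E$ is
projectively normal, after shrinking $C$ around $E[m]$ we can find quartic
forms $G_s$, regular in $s\in C$, which cut out $\sum x_i$.

Using the same letters for the quadrics and their equations, consider
$$\{QQ'+tG_s=0\}\subset\PP^3\times C\times\A^1.$$
Near $t=0$, it is singular only along the $16$ curves $Q=Q'=G_s=t=0$,
where it has ordinary double points. Blowing up the divisor $Q'=t=0$ gives
a small resolution $W$. Over a neighborhood of $C\times\{0\}$, this is a
degeneration as in Section \ref{deg}. The fibers are smooth quartics for
$t\ne0$, and they are $Q\cup_EY_s$ for $t=0$.

The kernel of $H_2(Q)\oplus H_2(Y_s)\to H_2(Q\cup Y_s)$ is generated by
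$(E,-E)$. So the graphs \emph{of class $m\alpha$} are those whose total
classes on the two components are
\begin{equation}\label{split}
(m\alpha_1+jE,\ m\alpha_2-jE)
\end{equation}
for some $j\in\Z$. By \eqref{periods}, they all satisfy
\begin{equation}\label{ms}
\sum_v\pm\gamma_v(s,p)=ms\,.
\end{equation}
By Lemma \ref{abel}, the corresponding maps lie over $E[m]\subset C$.

\subsection{The contribution of a torsion point}

\begin{Proposition}\label{point}
For $\tau\in E[m]$, the sum over the graphs of class $m\alpha$ is
$$\sum_\Gamma\Cont_\tau(\Gamma)
=R\Big(\frac m{\ord\tau}\,,\ m^2(2h-2)\Big)\,.$$
\end{Proposition}

\begin{proof}
Let $S_0=Q\cup Y_\tau$, and let $\Omega$ be a small bidisk centered at
$(\tau,0)$. We use integer coefficients unless a sheaf is indicated.

\smallskip
\emph{Lattices.} This step is the standard topology of a type II
degeneration, compare \cite{Fr}. Put $I=H^1(E)$. The Mayer-Vietoris
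sequence
$$0\to I\to H^2(S_0)\to\Pic(Q)\oplus\Pic(Y_\tau)\to\Z\to0$$
shows that $H^2(S_0)$ is free of rank $21$. The family $W_\Omega$ retracts
onto $S_0$, and the induced map from a smooth fiber $S$ collapses a circle
bundle onto $E$ \cite{Cl}. Its Leray sequence is
$$H^0(E)\to H^2(S_0)\to H^2(S)\to H^1(E)\,.$$
So the middle map has cyclic kernel and torsion-free cokernel. Let $\xi$
be the class of the divisor $Q\times C\times\{0\}\subset W$. It vanishes
on $S$ and restricts to the primitive vector $(-E,E)$ on the components of
$S_0$. Hence $\xi$ generates the kernel, and
$$\Lambda_0=H^2(S_0)/\Z\xi$$
is a primitive sublattice of rank $20$ in $H^2(S)$. The quotient
$\Lambda_0/I$ is torsion-free, again because $(-E,E)$ is primitive.
Classes in $I$ vanish on both components, so they are orthogonal to
$\Lambda_0$. Comparing ranks gives $I=\Lambda_0^\perp$ in $H^2(S)$.

\smallskip
\emph{The Noether-Lefschetz locus.} Every fiber of $W_\Omega\to\Omega$ has
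$H^1(\OO)=0$ and $H^2(\OO)\cong\C$. The exponential sequence therefore
assigns to each $a\in H^2(S_0)=H^2(W_\Omega)$ a holomorphic function $f_a$
on $\Omega$, additive in $a$. Its zero scheme is the locus where $a$ is
the class of a line bundle.

A line bundle on $Q\cup Y_s$ is a pair of line bundles with isomorphic
restrictions to $E$. By \eqref{periods}, the pair $m\alpha$ glues over a
subscheme of $C$ near $\tau$ exactly when $ms=0$ on that subscheme. It
therefore defines a class $c\in H^2(S_0)$, and $f_c(s,0)$ has a simple
zero at $\tau$. After shrinking $\Omega$, the locus $f_c=0$ is a smooth
curve mapping isomorphically to the $t$-disk.

For $a\in I$, the values $f_a(\tau,0)$ form the lattice
$H^1(E)\subset H^1(E,\OO)=H^2(S_0,\OO)$. Shrinking $\Omega$ again, we may
assume that $|f_a|>|f_c|$ on $\Omega$ for all nonzero $a\in I$.

Consider the maps to the fibers over $\Omega$ which have class $m\alpha$
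in $H_2(W_\Omega)$. They include all the maps of class $c$ to smooth
fibers. Conversely, on a smooth fiber, the class of such a map has the same
pairing with $\Lambda_0$ as $c$ does. So it is $c+a$ with $a\in I$. It is
algebraic, so $f_c+f_a=0$ at that point, which forces $a=0$ and $f_c=0$.
At $t=0$, the maps lie over $\tau$. Thus the moduli space lies over the
curve $f_c=0$ and is proper over the $t$-disk. Its virtual degree is
$\sum_\Gamma\Cont_\tau(\Gamma)$ at $t=0$, and is $R_c(u)$ at $t\ne0$ by
Section \ref{k3}(a).

\smallskip
\emph{Square and divisibility.} Computing on the two components gives
$c^2=m^2(2h-2)$ and $c\cdot H=m(2h+1)>0$. Since $\Lambda_0$ is primitive,
$k$ divides $c$ in $H^2(S)$ if and only if $k$ divides some $c+j\xi$ in
$H^2(S_0)$. The coefficient of $e_3$ then forces $k\mid j$. So the
condition is that $c=kc'$ for some $c'\in H^2(S_0)$. Such a class has
$f_{c'}(\tau,0)=0$, so it comes from a line bundle on $S_0$. It exists if
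and only if $k\mid m$ and the pair $\frac mk\alpha$ glues, that is,
$\frac mk\tau=0$. Hence $c$ has divisibility $m/\ord\tau$.
\end{proof}

\section{The Katz-Klemm-Vafa formula}\label{fin}

\subsection{Reduction to trees}
By \eqref{ms}, Proposition \ref{gluing} applies to the graphs of class
$m\alpha$ with $\psi(s)=s$. Only graphs $mT$ survive the average. For
these, the coefficient of $e_3$ in \eqref{split} shows that $m\mid j$. The
classes \eqref{split} must also have nonnegative degree on the nef classes
$A$ and $A'$, which gives
$$m+2j\ge0\,,\qquad-2j\ge0\,.$$
Hence $j=0$ and $\sum_v\pm\gamma_v/m=s$. Propositions \ref{gluing} and
\ref{point} now give
\begin{equation}\label{trees}
m\sum_{\tau\in E[m]}\chi(\tau)\,
R\Big(\frac m{\ord\tau}\,,\ m^2(2h-2)\Big)=\sum_T\wt(T)\,,
\end{equation}
where $T$ runs over the trees of total class $\alpha_1$ on $Q$ and
$\alpha_2$ on $Y_s$.

\subsection{Proof of Theorem \ref{main}}
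Let $T$ be a tree in \eqref{trees} with $\wt(T)\ne0$. Each vertex class
has an effective multiple, while $\alpha_1\cdot A=1$ and
$\alpha_2\cdot A'=0$. So exactly one vertex is not vertical. It has class
$B+nA$ on $Q$ with $n\ge0$, and we call it the \emph{root}. By Lemma
\ref{vertical}, the other vertices are caps, tubes and tangents.

Thus $T$ is a union of \emph{branches}. A branch leaves the root, passes
through tubes lying alternately on $Y_s$ and on $Q$, and ends at a cap or
a tangent. All its edges have the same weight. The automorphisms of $T$
permute identical branches.

Conversely, every collection of branches of total class $\alpha_2$ on
$Y_s$ comes from exactly one such tree. Indeed, the edge weights add up to
$\alpha_2\cdot E=2h+2$. If the branches have total class $n'A$ on $Q$, the
weights at the root add up to $2(h-n')+2$. The root must then have class
$B+(h-n')A$, and the total class on $Q$ is $\alpha_1$.

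We now distribute $\wt(T)$ among the branches using \eqref{capval} and
Proposition \ref{values}. The root supplies an overall factor $1/\eps_1$
and a factor $(-1)^{k-1}/k$ for each branch of weight $k$. Pair every
other vertex with the edge that precedes it. A tube or a cap then
contributes $1$. A tangent of weight $2w$ contributes
$$-\frac{\eps_{2w}}{2\eps_w}=-4\,\frac{[2mw]^2}{[mw]^2}
=-4\,(2+y^w+y^{-w})\,,\qquad y=e^{\sqrt{-1}\,mu}.$$
Record the class $aA'+\sum b_ie_i$ on $Y_s$ by the monomial
$q^a\prod t_i^{b_i}$. There are two kinds of branches.
\begin{enumerate}
\item[$\bullet$] A branch of weight $k$ which has $j\ge0$ tubes on $Y_s$
and ends at a cap has monomial $(q^jt_i)^k$ or $(q^{j+1}t_i^{-1})^k$. Its
factor is $(-1)^{k-1}/k$.
\item[$\bullet$] A branch of weight $2w$ which has $j\ge1$ edges and ends
at a tangent has monomial $q^{jw}$. The tangent lies on $Y_s$ for odd $j$
and on $Q$ for even $j$. The factor is $\frac2w(2+y^w+y^{-w})$.
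\end{enumerate}
The sum over collections of branches, divided by automorphisms, is the
exponential of the sum over single branches. The sums over $k$ and $w$ are
logarithms. Therefore $\sum_T\wt(T)$ is the coefficient of $q^ht_1t_2$ in
$$\frac1{\eps_1}\
\prod_{i=1}^{16}\prod_{j\ge0}(1+q^jt_i)(1+q^{j+1}t_i^{-1})\
\prod_{j\ge1}\frac1{(1-q^j)^4(1-yq^j)^2(1-y^{-1}q^j)^2}\,.$$
The Jacobi triple product identity reads
$$\prod_{j\ge0}(1+q^jt)(1+q^{j+1}t^{-1})
=\prod_{j\ge1}\frac1{1-q^j}\ \sum_{b\in\Z}q^{b(b-1)/2}\,t^b.$$
Its coefficients of $t^0$ and $t^1$ both equal $\prod_j(1-q^j)^{-1}$.
Since $\eps_1=[m]^2$, the sum over the trees is the coefficient of $q^h$ in
$$\frac1{[m]^2}\prod_{j\ge1}
\frac1{(1-q^j)^{20}(1-yq^j)^2(1-y^{-1}q^j)^2}\,.$$
By \eqref{K}, this coefficient is $K_h(mu)$. \qed

\subsection{Proof of Theorem \ref{kkv}}
Classes of negative square are covered by Section \ref{k3}(b). Fix an even
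integer $\nu\ge0$. The possible divisibilities are the $k$ with
$2k^2\mid\nu$. For these, define series $P_k$ recursively by
$$R(k,\nu)=\sum_{d\mid k}P_d\,.$$
Suppose $\nu=m^2(2h-2)$. A divisor $d$ of $m$ divides $m/\ord\tau$ exactly
when $\tau\in E[m/d]$, and $\chi$ is nontrivial on $E[m/d]$ unless $d=m$.
So Theorem \ref{main} says that
$$K_h(mu)=m\sum_{d\mid m}P_d\sum_{\tau\in E[m/d]}\chi(\tau)=m\,P_m\,.$$
Let $\beta$ have square $\nu$, and write $(\beta/d)^2=2h_d-2$. We conclude
that
$$R_\beta(u)=\sum_{d\mid\beta}\frac1d\,K_{h_d}(du)
=\sum_{d\mid\beta}\frac1d\sum_{g\ge0}r_{g,h_d}\,[d]^{2g-2}.$$
Since \eqref{bps} determines the BPS counts uniquely, we have
$r_{g,\beta}=r_{g,h}$ whenever $\beta^2=2h-2$. \qed

\end{document}
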